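\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}

\begin{document}

\title[Simple Schubert problems]{Galois groups of simple Schubert problems in all Lie types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Schubert problem is simple if all but at most two of its conditions are divisors. Leykin and Sottile conjectured that a simple Schubert problem on a Grassmannian has full symmetric Galois group. We prove this for the generalized Grassmannians of every complex simple Lie group, and then go further in two ways. First, we show that any Schubert problem on a generalized Grassmannian with at least two divisor conditions has Galois group a wreath product with a symmetric base. Second, we attach a poset to a simple Schubert problem on an arbitrary flag variety and show that, apart from explicit exceptional cases, the Galois group is the generalized wreath product of symmetric groups over this poset. As an application, we determine the Galois group of every simple Schubert problem on every flag manifold of type A.
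\end{abstract}

\maketitle

\section{Introduction}

Schubert calculus counts the solutions to incidence problems on flag varieties. As the data of such a problem travel around loops, the solutions are permuted, and the resulting permutations form the Galois group of the problem \cite{Harris}. A small group reveals structure among the solutions that their number does not show, and the full symmetric group certifies that there is none. Thus a basic problem in Schubert calculus is to decide when the Galois group is the full symmetric group.

Vakil \cite{Vakil} gave degeneration criteria for the Galois group to contain the alternating group, along with examples, following Derksen, where it does not. A small example on a flag manifold appears in \cite{RSSS}. The alternating group is known to be present for all problems on Grassmannians of $2$-planes \cite{BMS} and for many further families \cite{LR,MSW}, and Sottile and White \cite{SW} proved double transitivity for problems with only special conditions. The degeneration criteria do not separate the alternating group from the symmetric group. On the strength of numerical computations, Leykin and Sottile \cite{LS} conjectured that the group is symmetric for every \emph{simple} problem on a Grassmannian, meaning one with at most two conditions that are not divisors. The survey \cite{SY} describes this subject and notes that its study has been limited to type A.

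In this paper, we determine the Galois groups of simple problems for all simple Lie groups. Our main result, Theorem~\ref{thm:simple}, is that they are symmetric on every generalized Grassmannian. This includes the conjecture of Leykin and Sottile together with its analogs for the symplectic, orthogonal and exceptional Grassmannians. Theorem~\ref{thm:two} allows any number of further conditions. On other flag varieties a simple problem may split into stages, and Theorem~\ref{thm:wreath} shows that this accounts for all of its structure, except in certain cases outside type A that we leave open. The situation parallels that of sparse polynomial systems, where Esterov \cite{Esterov} proved that reduced irreducible systems have symmetric Galois group, and where reducible systems are more delicate \cite{EL}.

We follow Harris \cite{Harris} in proving double transitivity and then exhibiting a transposition. For general hyperplane sections these two steps are the uniform position theorem, and the second rests on the classical fact that a general tangent hyperplane determines its point of tangency \cite{ACGH}. Schubert divisors form a small, nonlinear family of hyperplane sections, and two of them can meet in a reducible or nonreduced variety. Our main tool is a description, uniform across Lie types, of when this happens.

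The paper proceeds as follows. We recall flag varieties in Section~\ref{s:flags} and state our results in Section~\ref{s:galois}. In Section~\ref{s:pairs}, we study the intersection of two Schubert divisors. We use this to prove double transitivity in Section~\ref{s:double} and to construct transpositions in Section~\ref{s:trans}. In Section~\ref{s:grass}, we apply these results to generalized Grassmannians, and in Section~\ref{s:wreath} to arbitrary flag varieties.

\section{Flag varieties and Schubert divisors}
\label{s:flags}

We work over $\C$. Let $G$ be a simple, simply connected group with Borel subgroup $B$ and maximal torus $T\subset B$. To a node $i$ of the Dynkin diagram belong a simple root $\alpha_i$, a reflection $s_i$, Chevalley generators $e_i,f_i$, a fundamental weight $\omega_i$ and a maximal parabolic subgroup $P_i$. We call $i$ \emph{special} if it is the long end of a multiple bond. There is at most one special node, and there is none in the simply laced types.

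Let $V=V(\omega_i)$ have highest weight vector $v$. The \emph{generalized Grassmannian} of the node $i$ is
\[
X \ = \ G/P_i \ = \ G\cdot[v] \ \subset \ \PP(V).
\]
Let $X^*\subset\PP(V^*)$ be the closed orbit. The translates of the Schubert divisor of $X$ are the sections of $X$ by the hyperplanes $h\in X^*$. On any flag variety $G/P$, each Schubert divisor is pulled back from some $G/P_i$, and we call $i$ its node. We write points of projective spaces and vectors representing them with the same letter. For $y\in X$, set
\[
D_y \ = \ \{h\in X^* \mid h(y)=0\}.
\]
This is a translate of the Schubert divisor of $X^*$. It is a reduced hyperplane section, and $H^0(D_y,\OO(1))=V/\C y$. In particular, $D_y$ spans the hyperplane $y^\perp$.

We use the following standard facts; see \cite{Brion,BK}. The variety $X$ is cut out by quadrics. Schubert varieties are normal, and those in $X$ are linear sections of $X$. By Kleiman's theorem \cite{Kleiman}, general translates of Schubert varieties meet in a normal, possibly disconnected, variety of the expected dimension. General translates of $m$ Schubert divisors meet a given variety of dimension $m$ transversally, and away from any given closed subset of smaller dimension. The intersection of two general translates of Schubert varieties is a \emph{Richardson variety}, and it is irreducible when nonempty. The next lemma and its proof are due to Knutson, Lam and Speyer \cite[\S4]{KLS}.

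\begin{lemma}
\label{lem:project}
Let $Y\subset G/P$ be a Richardson variety and $\pi:G/P\to G/Q$ a projection. Then $\pi(Y)$ is normal and $Y\to\pi(Y)$ has connected fibers.
\end{lemma}

\begin{proof}
We may replace $Y$ by its preimage in $G/B$. For $\mathcal L$ ample on $G/Q$, the restriction $H^0(G/Q,\mathcal L^n)\to H^0(Y,\pi^*\mathcal L^n)$ is onto for all $n\geq0$ by \cite[Proposition~1]{BL}. Hence $\pi_*\OO_Y=\OO_{\pi(Y)}$, which gives both claims.
\end{proof}

\section{Galois groups}
\label{s:galois}

A \emph{Schubert problem} on $G/P$ is a list of Schubert varieties, called conditions, whose codimensions add up to $\dim G/P$. General translates of these meet in a set $S$ of $d$ points, and we always assume $d>0$. The \emph{Galois group} $\Gamma\subseteq\Sym_d$ is the monodromy group of $S$ as the translates vary. It is transitive because the incidence variety is irreducible. Letting the translates vary only in a subfamily, whose general member still has $d$ transverse solutions, gives a subgroup of $\Gamma$. The problem is \emph{simple} if at most two of its conditions are not divisors.

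\begin{theorem}
\label{thm:simple}
Every simple Schubert problem on a generalized Grassmannian has Galois group $\Sym_d$.
\end{theorem}

For example, taking every condition to be a divisor gives $\Sym_{16}$ on the Lagrangian Grassmannian $LG(3,6)$, $\Sym_{78}$ on the Cayley plane, and $\Sym_{13110}$ on the Freudenthal variety.

\begin{theorem}
\label{thm:two}
Consider a Schubert problem on a generalized Grassmannian with $m\geq2$ divisor conditions. Let $Y$ be the intersection of general translates of the other conditions, and let $\Gamma_0$ be the group that $\Gamma$ induces on the $r$ components of $Y$. Then $\Gamma=\Sym_{d/r}\wr\Gamma_0$. In particular, $\Gamma=\Sym_d$ if $Y$ is connected.
\end{theorem}

Now consider a simple problem on an arbitrary $G/P$. It consists of a Richardson variety $Y$ of dimension $m$ and divisors with nodes $i_1,\ldots,i_m$. Set $X_a=G/P_{i_a}$. For $A\subseteq[m]=\{1,\ldots,m\}$, let $\pi_A$ be the projection to $\prod_{a\in A}X_a$, and set
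\begin{equation}
\label{e:rho}
Y_A \ = \ \pi_A(Y), \qquad \rho(A) \ = \ \dim Y_A .
\end{equation}
The function $\rho$ is submodular, being the rank of $d\pi_A$ at a general point, and $\rho(A)\geq|A|$ because $d>0$. Call $A$ \emph{tight} if $\rho(A)=|A|$. Unions and intersections of tight sets are tight. For $A$ tight, the divisors indexed by $A$ cut $Y_A$ in a finite set $S_A$, and $\pi_A$ maps $S$ to $S_A$.

\begin{definition}
\label{def:blocks}
Two elements of $[m]$ are in the same \emph{block} if they lie in the same tight sets. For a block $p$, let $I_p$ be the smallest tight set containing $p$, and order the blocks by inclusion of these sets. The set $I_p^-=I_p\setminus p$ is tight, and the \emph{degree} of $p$ is $d_p=|S_{I_p}|/|S_{I_p^-}|$. The block $p$ is \emph{exceptional} if $d_p>1$ and either $|p|=1$ or all divisors in $p$ have the special node.
\end{definition}

Let $\mathcal W$ be the group of all permutations of $S$ that preserve, for each tight $A$, the partition of $S$ into fibers of $\pi_A$. Clearly $\Gamma\subseteq\mathcal W$. It follows from \eqref{e:fiber} below that $\mathcal W$ is the generalized wreath product \cite{BPRS} of the groups $\Sym_{d_p}$ over the poset of blocks.

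\begin{theorem}
\label{thm:wreath}
If a simple Schubert problem on $G/P$ has no exceptional block, then $\Gamma=\mathcal W$, and
\[
d \ = \ \prod_p d_p, \qquad |\Gamma| \ = \ \prod_p (d_p!)^{\prod_{q<p}d_q}.
\]
In type A there are no exceptional blocks.
\end{theorem}

For example, let $Y$ consist of the flags $E_2\subset E_4\subset\C^6$ with $E_2$ in a fixed $\C^4$, and impose four divisor conditions on each of $E_2$ and $E_4$. There are two comparable blocks of degree $2$, so $\Gamma=\Sym_2\wr\Sym_2$. At the other extreme, Theorems~\ref{thm:simple} and~\ref{thm:wreath} give $\Gamma=\Sym_d$, in every type, for a simple problem with a single block in which every Schubert divisor of $G/P$ occurs. When there are several blocks and one is exceptional, we claim only that $\Gamma\subseteq\mathcal W$.

\section{Pairs of Schubert divisors}
\label{s:pairs}

In this section $G$ has rank at least $2$ and $X=G/P_i$. Write $\omega=\omega_i$ and $D=D_v$, and let $L\supset T$ be the Levi subgroup of $P_i$. For an extremal weight $\mu$ of $V$, let $v_\mu$ be a vector of weight $\mu$ and $h_\mu\in X^*$ the dual functional.

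The Schubert varieties of codimension one in $D$ are the closures $\Sigma_j$ of the orbits $B\cdot h_{s_js_i\omega}$, for $j$ adjacent to $i$. Their complement in $D$ is an affine space, so they freely generate the class group of $D$. By Borel's fixed point theorem, every effective divisor on $D$ is linearly equivalent to a nonnegative combination of them. The Chevalley formula says that the section $f_iv$ of $\OO_D(1)$ has divisor
\begin{equation}
\label{e:chevalley}
\sum_j c_j\Sigma_j, \qquad c_j \ = \ -\langle\alpha_i,\alpha_j^\vee\rangle .
\end{equation}

Let $V_j\subset V$ be the sum of the weight spaces $V_\mu$ for which $\alpha_j$ does not occur in $\omega-\mu$, and set $X(j)=X\cap\PP(V_j)=P_j\cdot[v]$. This is a generalized Grassmannian in its minimal embedding, for the component containing $i$ of the diagram with $j$ deleted. We call its translates \emph{$j$-residues}. Comparing $B$-orbits shows that $\Sigma_j$ consists of the $h\in X^*$ that vanish on $V_j$. In particular, $\Sigma_j$ is stable under $P_j$. For $y\in X$, we have
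\begin{equation}
\label{e:contain}
\Sigma_j\subset D_y \quad\Longleftrightarrow\quad y\in X(j).
\end{equation}
Indeed, both conditions are $B$-invariant, and if $v_\mu\notin V_j$ then $h_\mu$ lies in $\Sigma_j$ but not in $D_{v_\mu}$.

The \emph{arm} of a neighbor $j$ of $i$ is the component containing $j$ of the diagram with $i$ deleted. We call $j$ \emph{good} if its arm has type A with $j$ at an end, and $\alpha_j$ is not longer than $\alpha_i$. The latter condition means that $\langle\alpha_j,\alpha_i^\vee\rangle=-1$. We begin with a rigidity statement, of the kind studied for Grassmannians in \cite{Coskun}.

\begin{lemma}
\label{lem:rigid}
If $j$ is good, then every effective divisor on $D$ linearly equivalent to $\Sigma_j$ has the form $g\Sigma_j$ with $g\in L$.
\end{lemma}

\begin{proof}
The open $P_i$-orbit in $D$ meets every $\Sigma_l$, so its complement has codimension at least $2$. Since $P_i$ has trivial Picard group, line bundles on this orbit can be linearized \cite{KKLV}. As $D$ is normal, $M=H^0(D,\OO(\Sigma_j))$ is therefore a finite-dimensional $P_i$-module. Let $\sigma_l$ be the section defining $\Sigma_l$. The only $B$-stable effective divisor in the class of $\Sigma_j$ is $\Sigma_j$, so $\C\sigma_j$ is the only $B$-stable line in $M$.

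The line $\C\sigma_l$ is stable under $P_i\cap P_l$, so its weight for $[L,L]$ is a multiple of $\omega_l$. By \eqref{e:chevalley}, the product $\prod_l\sigma_l^{c_l}=f_iv$ has weight $\sum_l c_l\omega_l$ for $[L,L]$. Hence $\sigma_j$ has weight $\omega_j$. The $L$-module $M_0$ that it generates is thus the defining representation of the special linear group of the arm of $j$, and all lines in $M_0$ are conjugate under $L$. It remains to show that $M=M_0$.

Grade $M$ by the center of $L$, so that $e_i$ raises degree and the other $e_l$ preserve it. The part of top degree is killed by the unipotent radical of $P_i$. It contains only one $B$-stable line, and so it equals $M_0$. Suppose that $M\neq M_0$, and choose a weight vector $\phi\notin M_0$ with $e_l\phi\in M_0$ for all $l$. For reasons of degree, $e_l\phi=0$ for $l\neq i$. Since $\C\phi$ is not $B$-stable, $e_i\phi\neq0$. For $l\neq j$ in the arm of $j$, the operator $e_l$ commutes with $e_i$ and hence kills $e_i\phi$. Therefore $e_i\phi$ is a multiple of $\sigma_j$ or of $f_j\sigma_j$.

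Now $(\phi/\sigma_j)f_iv$ is a nonzero element of $H^0(D,\OO(1))=V/\C v$, and it has weight $\omega-2\alpha_i$ or $\omega-2\alpha_i-\alpha_j$. The first is not a weight of $V$. Neither is the second, since $s_i$ takes it to $\omega-\alpha_j$. This is a contradiction.
\end{proof}

For distinct $y,y'\in X$, we regard $D_y\cap D_{y'}$ as a divisor on $D_y$. We call it \emph{prime} if it is reduced and irreducible.

\begin{lemma}
\label{lem:pair}
Let $y,y'$ be distinct points of $X$.
\begin{enumerate}
\item If $D_y\cap D_{y'}$ is not prime, then $y$ and $y'$ lie on a common $j$-residue for some good $j$.
\item If $i$ is not special, then every hyperplane section of $D_y$ is reduced.
\item If $D_y\cap D_{y'}$ has a multiple component, then the line through $y$ and $y'$ lies in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $y=v$. Let $c=\sum_jc_j$, so that $c\leq3$. If $i$ is special or trivalent, which covers the case $c=3$, then inspection of the Dynkin diagrams shows that all neighbors of $i$ are good. Otherwise, if $c=2$, then $i$ has two neighbors. At least one is good, because only one side of $i$ can contain a multiple bond or a trivalent node.

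A divisor in the class \eqref{e:chevalley} that is not prime is a sum of at least two prime divisors, and so $c\geq2$. If $c=2$, these have the classes of the two summands in \eqref{e:chevalley}. If $c=3$, one of them has the class of a single $\Sigma_j$. In both cases some component has the class of $\Sigma_j$ with $j$ good. By Lemma~\ref{lem:rigid} it is $g\Sigma_j$ with $g\in L$, and \eqref{e:contain} gives $y,y'\in gX(j)$. This proves (1).

A multiple component of a hyperplane section must have the class of a $\Sigma_j$ with $c_j\geq2$. Then $i$ is special, which proves (2). In that case $j$ is good, and after deleting $j$ the node $i$ is an end of a component of type A. Thus $X(j)$ is a linear space, and (3) follows as above.
\end{proof}

\begin{lemma}
\label{lem:family}
Let $Y\subset X$ be an irreducible subvariety of positive dimension. If $D_y\cap D_{y'}$ fails to be prime for a dense set of pairs $(y,y')\in Y^2$, then either $Y$ lies in a residue or the linear span of $Y$ lies in $X$.
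\end{lemma}

\begin{proof}
Lying on a common $j$-residue is a closed condition on pairs. By Lemma~\ref{lem:pair}, there is one good $j$ for which it holds on all of $Y^2$. Let the arm of $j$ have $k$ nodes, with ends $j$ and $l$. In $V(\omega_l)$, let $U$ and $U'$ be the submodules generated by the highest weight vector under the Levi subgroups of $P_i$ and $P_j$, respectively. Then $U'\subset U$, and their dimensions are $k$ and $k+1$. The stabilizer of $U'$ is $P_j$. Any two weights of $U$ differ by a root, and $\bigwedge^{k+1}U$ has weight $\omega_i$ because $\langle\alpha_j,\alpha_i^\vee\rangle=-1$. Thus $y=gv\mapsto U_y=gU$ embeds $X$ in a Grassmannian, and $U_y\supset gU'$ whenever $y\in gX(j)$.

For distinct $y,y'\in Y$, the space $U_y\cap U_{y'}$ therefore has dimension $k$, and it determines a $j$-residue through $y$ and $y'$. If all $U_y$ with $y\in Y$ contain a common $k$-dimensional space, then these residues coincide, and $Y$ lies in one of them.

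Otherwise, since the spaces $U_y$ meet pairwise in codimension one, they all lie in a space $C$ of dimension $k+2$. Fix distinct $y,y'\in Y$ and a maximal torus $T'$ fixing both. Then $C=U_y+U_{y'}$ has a basis of extremal vectors with distinct $T'$-weights $\varepsilon_0,\ldots,\varepsilon_{k+1}$, where $U_y$ omits $\varepsilon_{k+1}$ and $U_{y'}$ omits $\varepsilon_k$. Choose $y''\in Y$ such that $U_{y''}$ does not contain $U_y\cap U_{y'}$. The equation of $U_{y''}$ in $C$ has a nonzero coordinate at some $\varepsilon_t$ with $t<k$. The weights lie on a sphere, so each is a vertex of their convex hull. Hence the closure of $T'y''$ contains the coordinate hyperplane omitting $\varepsilon_t$.

This hyperplane is a $T'$-fixed point of $X$ whose weights include $\varepsilon_k$ and $\varepsilon_{k+1}$, so $\gamma=\varepsilon_{k+1}-\varepsilon_k$ is a root. The extremal weights of $y$ and $y'$ in $V$ differ by $\gamma$. It follows that the orbit of $y$ under the $SL_2$ of $\gamma$ is the line through $y$ and $y'$. Thus $X$ contains every secant line of $Y$. Since $X$ is cut out by quadrics, it contains the span of $Y$.
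\end{proof}

We can now pass to a smaller family of divisors in which these degeneracies do not occur.

\begin{proposition}
\label{prop:restrict}
Let $Y\subset X$ be an irreducible subvariety that is neither a point nor a line. There is a generalized Grassmannian $X'$, in its minimal embedding, with $Y\subseteq X'\subseteq X$ and the following properties.
\begin{enumerate}
\item For general $y,y'\in Y$, the divisors $D'_y$ and $D'_{y'}$ of $(X')^*$ have prime intersection.
\item There is an embedding $(X')^*\to X^*$ that extends each hyperplane of the span of $X'$ to a hyperplane of $\PP(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If (1) fails for $X$, use Lemma~\ref{lem:family} to replace $X$ by a residue or a linear subspace, and repeat. A projective space of dimension at least $2$ satisfies (1), and passing to a residue lowers the rank, so the process stops.

It suffices to check (2) for one step. Take a Hermitian form on $V$ invariant under a maximal compact subgroup of $G$. This subgroup is transitive on $X$ and on the set of $j$-residues. The functionals $(\,\cdot\,,x)$ with $x\in X$ are the points of $X^*$, and those with $x\in X'$ restrict to the points of $(X')^*$. Hence extension by zero on the orthogonal complement of the span of $X'$ maps $(X')^*$ into $X^*$.
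\end{proof}

\section{Double transitivity}
\label{s:double}

Fix nodes $i_1,\ldots,i_m$, with repetition allowed, and set $X_a=G/P_{i_a}$, $H=\prod_aX_a^*$ and $N=\dim H$. Let $F\subset\prod_aX_a$ be a closed, irreducible, normal subvariety of dimension $m$, and define $\rho(A)=\dim\pi_A(F)$ as in \eqref{e:rho}. We call $F$ \emph{strict} if $\rho(A)>|A|$ for every nonempty proper subset $A\subset[m]$. Set
\[
Z_F \ = \ \{(y,h)\in F\times H \mid h_a\in D_{y_a}\text{ for all }a\}.
\]
This is a locally trivial bundle over $F$, so it is irreducible and normal of dimension $N$. Let $d(F)$ be the degree of the projection $\psi:Z_F\to H$.

Let $F^\circ\subset F$ be a dense open set of smooth points at which each $d\pi_A$ has rank $\rho(A)$ and the whole fiber of $\pi_A$ has dimension $m-\rho(A)$. Let $W$ be the variety of triples $(y,y',h)$ with $y\in F^\circ$, $y'\neq y$ and $(y,h),(y',h)\in Z_F$. The \emph{coincidence set} of a pair $(y,y')$ is $J=\{a\mid y_a=y'_a\}$. The fiber of $W$ over this pair is
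\begin{equation}
\label{e:pairfiber}
\prod_{a\in J}D_{y_a}\times\prod_{a\notin J}(D_{y_a}\cap D_{y'_a}),
\end{equation}
which is pure of dimension $N-2m+|J|$ when nonempty. The pairs with coincidence set $J$ and $y\in F^\circ$ form a set of dimension at most $2m-\rho(J)$. If $E$ is a constructible set of such pairs, then the part $W_E$ of $W$ above $E$ satisfies
\begin{equation}
\label{e:count}
\dim W_E \ \leq \ \dim E+N-2m+|J| \ \leq \ N-(\rho(J)-|J|).
\end{equation}

Suppose that $F$ is strict and $d(F)\geq2$. No $\pi_a(F)$ is a point or a line, so Proposition~\ref{prop:restrict} gives subvarieties $X'_a\supseteq\pi_a(F)$. We call $H'=\prod_a(X'_a)^*\subseteq H$ the \emph{restricted family}, and we mark the corresponding objects $Z'_F$, $W'$, $N'$ with a prime. By Kleiman's theorem on $\prod_aX'_a$, a general member of $H'$ meets $F$ transversally in $d(F)$ points.

\begin{proposition}
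\label{prop:double}
Let $F$ be strict with $d(F)\geq2$. Then $W'$ has exactly one component of dimension at least $N'$. This component has dimension $N'$ and dominates $H'$. In particular, the monodromy group of $\psi:Z_F\to H$ is doubly transitive.
\end{proposition}

\begin{proof}
Apply \eqref{e:count} to the restricted family. Since $y\neq y'$, every coincidence set is proper. By strictness, the triples with $J\neq\varnothing$ form a set of dimension less than $N'$. So do the triples with $J=\varnothing$ that lie over a proper closed subset of $F^2$. Over a dense open subset of $F^2$, the fiber \eqref{e:pairfiber} is irreducible by Proposition~\ref{prop:restrict}. Thus there is exactly one component of dimension at least $N'$, and its dimension is $N'$.

A general member of $H'$ has at least two solutions, all in $F^\circ$. Hence some component of $W'$ dominates $H'$, and it must be this one. The dominant components correspond to the orbits of the monodromy group on ordered pairs of distinct solutions. So the group of the restricted family is doubly transitive, and it is a subgroup of the group of $\psi$.
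\end{proof}

\section{Transpositions}
\label{s:trans}

We keep the notation of Section~\ref{s:double} and first describe the ramification of $\psi$. Let $(y,h)\in Z_F$ with $y$ a smooth point of $F$. After choosing local trivializations, the function $h_a(y_a)$ has partial differentials
\[
\xi_a\in T_y^*F, \qquad \eta_a\in T^*_{h_a}X_a^* .
\]
The covector $\eta_a$ is nonzero exactly when $h_a$ is a smooth point of $D_{y_a}$, and then it is the conormal vector. Both covectors are induced by the linear form $u\mapsto h_a(uy_a)$ on $\g$, so $\xi_a\neq0$ implies $\eta_a\neq0$. Call $(y,h)$ \emph{regular} if $y$ is smooth and all $\eta_a\neq0$. By normality, the points that are not regular have codimension at least $2$ in $Z_F$. At a regular point $Z_F$ is smooth, the Jacobian of $\psi$ is a unit times $\det(\xi_1,\ldots,\xi_m)$, and the annihilator of the image of $d\psi$ is
\begin{equation}
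\label{e:conormal}
\Big\{(t_1\eta_1,\ldots,t_m\eta_m) \ \Big| \ \sum_a t_a\xi_a=0\Big\}.
\end{equation}

Let $\Delta\subset H$ be an irreducible divisor and $h$ a general point of $\Delta$. The fiber $\psi^{-1}(h)$ is finite, since the infinite fibers fill a proper closed subset of $Z_F$, whose image has codimension at least $2$. It consists of regular points. Each ramified point in this fiber lies on a divisor that maps onto $\Delta$. By generic smoothness, the image of $d\psi$ at such a point is $T_h\Delta$. Thus
\begin{equation}
\label{e:same}
\text{the space \eqref{e:conormal} is the same line for all ramified points above $h$.}
\end{equation}

For our applications we must treat several varieties at once.

\begin{proposition}
\label{prop:trans}
Let $m\geq2$, and let $F_1,\ldots,F_r\subset\prod_aX_a$ be distinct strict varieties of positive degree with the same function $\rho$. Assume one of the following.
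\begin{enumerate}
\item[(i)] Some node $i_a$ is not special.
\item[(ii)] All $X_a$ equal $X$, the $F_s$ lie in the diagonal copy of $X$, and $\bigcup_sF_s$ contains every line of $X$ that meets it in two points.
\end{enumerate}
Then the monodromy group of $\bigsqcup_sZ_{F_s}\to H$ is $\prod_s\Sym_{d(F_s)}$.
\end{proposition}

\begin{proof}
Suppose that $F=F_1$ has $d(F)\geq2$. We will find a transposition of two solutions on $F$ that fixes all other solutions. By Proposition~\ref{prop:double} its conjugates generate $\Sym_{d(F)}$, and by symmetry this proves the result. In case (i), number the factors so that $i_m$ is not special.

\emph{Step 1: a simple ramification divisor.}
We begin in the restricted family. Fix $y\in F^\circ$. Since $D'_{y_a}$ spans a hyperplane, the values of $\xi_a$ on $D'_{y_a}$ span the image of $d\pi_a^*$. Hence the values of the $\xi_a$ with $a\in A$ span a space of dimension $\rho(A)$.

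By Rado's theorem \cite{Rado}, a family of sets of vectors has a linearly independent transversal provided that any $t$ of the sets span at least $t$ dimensions. Let $a$ be $m-1$ or $m$, and take the sets of values of $\xi_1,\ldots,\xi_{m-2},\xi_a,\xi_a$. Strictness gives the hypothesis of the theorem. Therefore, for general $h_1,\ldots,h_{m-2}$, the covectors $\xi_1,\ldots,\xi_{m-2}$ are independent, and each of $\xi_{m-1},\xi_m$ defines a nonconstant rational map
\[
D'_{y_a} \ \dashrightarrow \ \PP\big(T_y^*F/\langle\xi_1,\ldots,\xi_{m-2}\rangle\big) \ \cong \ \PP^1 .
\]
Choose $h_{m-1}$ and $h_m$ with the same image, at which these maps are submersive. We obtain a regular point where $\det(\xi_1,\ldots,\xi_m)=0$ and where, for both $a=m-1$ and $a=m$,
\begin{enumerate}
\item[(a)] the covectors $\xi_1,\ldots,\xi_{m-2},\xi_a$ are independent;
\item[(b)] the determinant has nonzero derivative when $h_a$ alone moves in $D'_{y_a}$.
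\end{enumerate}

Let $R'$ be the component of the ramification divisor of $Z'_F$ through this point. By (b), it dominates $F$. If $R'\to H'$ had positive-dimensional general fibers, then the pairs of distinct points in these fibers would give a subset of $W'$ of dimension at least $N'$ that does not dominate $H'$. This contradicts Proposition~\ref{prop:double}. So $R'$ contains a point that satisfies (a) and (b) and lies in a finite fiber of $\psi$.

Let $R$ be the component of the ramification divisor of $Z_F$ through that point. Then $R$ dominates $F$, and $\Delta=\psi(R)$ is a divisor in $H$. At a general point of $R$, conditions (a) and (b) hold with $D_{y_a}$ in place of $D'_{y_a}$. In particular, the Jacobian vanishes simply along $R$, so the ramification index is $2$.

\emph{Step 2: uniqueness of the ramified point.}
Let $(y,h)$ be a general point of $R$. We claim that no other point of $\bigsqcup_sZ_{F_s}$ above $h$ is ramified. Granting this, a small loop around $\Delta$ gives the desired transposition.

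Suppose instead that $(y',h)\in Z_{F_s}$ is another ramified point. By (a), the relation among the $\xi_a$ at $y$ has $t_{m-1}t_m\neq0$. So \eqref{e:same} shows that
\begin{equation}
\label{e:tangent}
D_{y_a}\text{ and }D_{y'_a}\text{ are smooth and tangent at }h_a\quad\text{for }a=m-1,m.
\end{equation}
As $(y,h)$ varies, the triples $(y,y',h)$ sweep out an irreducible constructible set $K$ of dimension $N-1$ that dominates $R$. Let $E$ be its image in $F\times F_s$. After shrinking $K$, we may assume that the coincidence set $J$ is constant on $E$.

The estimate \eqref{e:count} remains valid for pairs in $F^\circ\times F_s$ once we shrink $F^\circ$. Indeed, $\pi_J(F)$ and $\pi_J(F_s)$ are irreducible of the same dimension. Either they are equal, or a general point of the first is not in the second. For the same reason $J\neq[m]$. There are two cases.

First suppose that $J\neq\varnothing$ or $\dim E<2m$. By \eqref{e:count} and strictness, $\dim W_E\leq N-1$. Therefore a general fiber of $K\to E$ is dense in a union of components of \eqref{e:pairfiber}. If $m\in J$, then $h_m$ can move freely in $D_{y_m}$ while $(y,h)$ stays in $R$, contrary to (b). So $m\notin J$, and the tangency \eqref{e:tangent} holds along a whole component of $D_{y_m}\cap D_{y'_m}$. This component is multiple. In case (i), this contradicts Lemma~\ref{lem:pair}(2). In case (ii), Lemma~\ref{lem:pair}(3) shows that the line through $y$ and $y'$ lies in $X$, and hence in $\bigcup_sF_s$. It also lies in every $h_a$, which contradicts the finiteness of the fiber above $h$.

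Next suppose that $J=\varnothing$ and $E$ is dense in $F\times F_s$. A general fiber of $K\to E$ now has codimension at most one in \eqref{e:pairfiber}. Since \eqref{e:tangent} constrains two different factors, in one of them it must hold along a whole component, which is then multiple. Thus $K$ lies in an $N$-dimensional component $W_1$ of $Z_F\times_HZ_{F_s}$ whose general fiber over $F\times F_s$ is not generically reduced. In characteristic zero, this means that the fiber product is not generically reduced along $W_1$. On the other hand, $W_1$ has a nonempty finite fiber above $h$, so it dominates $H$. The fiber product is \'etale over a general point of $H$, and so it is generically reduced along $W_1$. This contradiction proves the claim.
\end{proof}

\section{Generalized Grassmannians}
\label{s:grass}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
The variety $Y$ is normal, so its components $F_1,\ldots,F_r$ are disjoint and normal. They partition the solutions, and $\Gamma$ preserves this partition. As $\Gamma$ is transitive, each $F_s$ has degree $d/r$. Embed $F_s$ diagonally in $X^m$. Then $\rho(A)=m$ for all nonempty $A$, so $F_s$ is strict. Since $Y$ is a linear section of $X$, condition (ii) of Proposition~\ref{prop:trans} holds. Moving only the divisors therefore gives a subgroup $(\Sym_{d/r})^r$ of $\Gamma$, and it follows that $\Gamma=\Sym_{d/r}\wr\Gamma_0$.
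\end{proof}

With a single divisor condition, Step 2 above does not apply. Here we use the special form of Richardson curves.

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
The conditions that are not divisors meet in a Richardson variety $Y$ of dimension $m$. If $m=0$ then $d=1$, and if $m\geq2$ then Theorem~\ref{thm:two} applies. So let $m=1$. Then $Y$ is a $T$-stable curve. After a translation, it is the orbit of $v$ under the subgroup $SL_2(\beta)$ of a positive root $\beta$, and $d=\langle\omega_i,\beta^\vee\rangle$. For $d\geq2$ the group is doubly transitive by Proposition~\ref{prop:double}, so it suffices to find a transposition when $d\geq4$. The coefficients of the highest coroot show that $G$ then has type $E_7$, $E_8$ or $F_4$.

Suppose that $G$ is simply laced. Since $X^*$ is simply connected, there is a divisor $\Delta\subset X^*$ with nontrivial local monodromy. The ramification divisor of $\psi$ is $SL_2(\beta)$-invariant. In the fiber $D_v$ it is the hyperplane section given by a tangent vector to $Y$ at $v$, which is reduced by Lemma~\ref{lem:pair}(2). So every ramified point above a general $h\in\Delta$ has index $2$, and we must show that there is only one.

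Suppose that $y\neq y'$ are both ramified. Moving by $SL_2(\beta)$, we may assume that $y=v$ and $y'=s_\beta v$. Write $\p_z\subset\g$ for the stabilizer of a point $z$. By \eqref{e:same}, the nonzero linear forms $u\mapsto h(uy)$ and $u\mapsto h(uy')$ on $\g$ are proportional. Hence they vanish on $\p_h+\p_y+\p_{y'}$, and this subspace is proper. The space $\p_y+\p_{y'}$ is stable under $T$ and $s_\beta$, and it contains $\mathfrak{sl}_2(\beta)$. Every other $\beta$-string of roots is a single $s_\beta$-orbit, because $G$ is simply laced. So $\p_y+\p_{y'}$ is stable under $SL_2(\beta)$, and it contains $\p_z$ for all $z\in Y$. But if $h(z)\neq0$, then $\p_h$ and $\p_z$ are opposite and span $\g$. Thus $h$ contains $Y$, contradicting the finiteness of the fiber.

Finally, let $G$ have type $F_4$. In the usual coordinates, the only case is $\omega_i=2\varepsilon_1+\varepsilon_2+\varepsilon_3$ with $d=4$, and we may take $\beta=\varepsilon_1$ after applying the stabilizer of $\omega_i$ in the Weyl group. Consider the subgroup $\mathrm{Spin}_5$ whose roots lie in the span of $\varepsilon_1$ and $\varepsilon_2$. For this group, $v$ has weight $2\varepsilon_1+\varepsilon_2$, which is the highest weight of the vector representation plus twice that of the spin representation. These two weights take the values $2$ and $1$ on $\beta^\vee$. Hence for $g\in\mathrm{Spin}_5$, the hyperplane $g\cdot h_{\omega_i}$ restricts to $Y$ as a binary form $q\ell^2$, with $q$ quadratic and $\ell$ linear. For general $g$ the form $q\ell$ has three distinct roots, by Kleiman's theorem on the flag variety of $\mathrm{Spin}_5$. This fiber of $\psi$ thus consists of one double point and two simple points. Since $Z_Y$ is normal, it is locally irreducible at the double point, so the two nearby solutions are exchanged by monodromy while the other two stay fixed \cite{Harris}.
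\end{proof}

\section{Wreath products}
\label{s:wreath}

We return to a simple problem on an arbitrary $G/P$, with the notation of Section~\ref{s:galois}. By Lemma~\ref{lem:project}, each $Y_A$ is normal, and for $A'\subseteq A$ the map $Y_A\to Y_{A'}$ has connected fibers. Its general fiber is therefore normal and irreducible. In particular, $Y\to Y_{[m]}$ is birational and $S=S_{[m]}$.

Fix a block $p$, and abbreviate $I=I_p$ and $I^-=I_p^-$. For $s\in Y_{I^-}$, let $F_s\subset\prod_{a\in p}X_a$ be the fiber of $Y_I\to Y_{I^-}$ above $s$. For general $s$, it is irreducible and normal of dimension $|p|$, and $d(F_s)=d_p$. For $A\subseteq p$, we have
\[
\dim\pi_A(F_s) \ = \ \rho(I^-\cup A)-|I^-| .
\]
When $A$ is nonempty and proper, $I^-\cup A$ is not tight, so this dimension exceeds $|A|$. Thus for a general instance of the problem, the varieties $F_s$ with $s\in S_{I^-}$ are strict and have the same dimension function.

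\begin{lemma}
\label{lem:distinct}
For a general instance, the varieties $F_s$ with $s\in S_{I^-}$ are distinct.
\end{lemma}

\begin{proof}
Let $n=|I^-|$, and suppose the lemma fails. Then there is an irreducible constructible set $E$ of pairs $s\neq s'$ in $Y_{I^-}$, with $s$ general, $F_s=F_{s'}$ and a fixed coincidence set $J\subsetneq I^-$, such that a general instance has a pair from $E$ among its solutions. The count \eqref{e:count}, applied to $Y_{I^-}$, gives
\[
2n-|J| \ \leq \ \dim E \ \leq \ 2n-\rho(J).
\]
Hence $J$ is tight, and $E$ contains the general pair of points in a general fiber of $Y_{I^-}\to Y_J$. So $F_s$ is constant for general $s$ in such a fiber, and $\rho(J\cup p)=|J|+|p|$. Now $J\cup p$ is a tight set containing $p$ that is smaller than $I$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wreath}]
For $A$ tight, let $\Gamma_A$ be the monodromy group of $S_A$ as the divisors vary. Let $\mathcal W_A\supseteq\Gamma_A$ be the group of permutations of $S_A$ that preserve the partition into fibers over $S_{A'}$ for each tight $A'\subseteq A$. We prove that $\Gamma_A=\mathcal W_A$ by induction on $|A|$, the case $A=\varnothing$ being trivial.

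Choose a maximal block $p$ in $A$. Then $A'=A\setminus p$ is tight and contains $I^-$. Over a dense open subset of $Y_{I^-}$, the fiber product of $Y_{A'}$ and $Y_I$ is irreducible of dimension $|A'|+|p|=\dim Y_A$. There it coincides with $Y_A$. Therefore
\begin{equation}
\label{e:fiber}
S_A \ = \ S_{A'}\times_{S_{I^-}}S_I .
\end{equation}
In particular, $|S_A|=d_p|S_{A'}|$, and by induction $S_A$ maps onto $S_{A''}$ for every tight $A''\subseteq A$.

The group $\Gamma_A$ maps onto $\Gamma_{A'}=\mathcal W_{A'}$. By \eqref{e:fiber}, an element of the kernel of $\mathcal W_A\to\mathcal W_{A'}$ is determined by its action on the fibers of $S_I\to S_{I^-}$. So this kernel lies in $(\Sym_{d_p})^{|S_{I^-}|}$, which is trivial if $d_p=1$. If $d_p>1$, then $|p|\geq2$ and some node in $p$ is not special, because $p$ is not exceptional. By Lemma~\ref{lem:distinct}, Proposition~\ref{prop:trans}(i) applies to the varieties $F_s$ with $s\in S_{I^-}$. Moving only the divisors in $p$ therefore gives all of $(\Sym_{d_p})^{|S_{I^-}|}$. Thus $\Gamma_A=\mathcal W_A$, and the formulas for $d$ and $|\Gamma|$ follow from the same induction.

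It remains to consider type A. There is no special node, so we must show that $d_p=1$ when $|p|=1$. Let $Q$ be the stabilizer of $s\in Y_{I^-}$. The fiber of $\pi_{I^-}$ above $s$ in $G/P$ is a flag variety of the reductive quotient of $Q$. Each of the two Schubert varieties defining $Y$ meets this fiber in a set that is stable under a Borel subgroup of that quotient. Any two Borel subgroups share a maximal torus, so the curve $F_s$ is stable under a maximal torus of $G$. An irreducible curve in an ordinary Grassmannian that is stable under a maximal torus is a line, and so $d_p=1$.
\end{proof}

\begin{thebibliography}{KKLV89}

\bibitem[ACGH85]{ACGH}
E.~Arbarello, M.~Cornalba, P.~A. Griffiths, and J.~Harris.
\newblock {\em Geometry of algebraic curves, Vol.~I}.
\newblock Springer, New York, 1985.

\bibitem[BPRS83]{BPRS}
R.~A. Bailey, C.~E. Praeger, C.~A. Rowley, and T.~P. Speed.
\newblock Generalized wreath products of permutation groups.
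\newblock {\em Proc. London Math. Soc. (3)}, 47:69--82, 1983.

\bibitem[Bri05]{Brion}
M.~Brion.
\newblock Lectures on the geometry of flag varieties.
\newblock In {\em Topics in cohomological studies of algebraic varieties}, pages 33--85. Birkh\"auser, Basel, 2005.

\bibitem[BK05]{BK}
M.~Brion and S.~Kumar.
\newblock {\em Frobenius splitting methods in geometry and representation theory}.
\newblock Birkh\"auser, Boston, 2005.

\bibitem[BL03]{BL}
M.~Brion and V.~Lakshmibai.
\newblock A geometric approach to standard monomial theory.
\newblock {\em Represent. Theory}, 7:651--680, 2003.

\bibitem[BMS15]{BMS}
C.~J. Brooks, A.~Mart\'in del Campo, and F.~Sottile.
\newblock Galois groups of Schubert problems of lines are at least alternating.
\newblock {\em Trans. Amer. Math. Soc.}, 367:4183--4206, 2015.

\bibitem[Cos11]{Coskun}
I.~Coskun.
\newblock Rigid and non-smoothable Schubert classes.
\newblock {\em J. Differential Geom.}, 87:493--514, 2011.

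\bibitem[Est19]{Esterov}
A.~Esterov.
\newblock Galois theory for general systems of polynomial equations.
\newblock {\em Compos. Math.}, 155:229--245, 2019.

\bibitem[EL]{EL}
A.~Esterov and L.~Lang.
\newblock Permuting the roots of univariate polynomials whose coefficients depend on parameters.
\newblock arXiv:2204.14235.

\bibitem[Har79]{Harris}
J.~Harris.
\newblock Galois groups of enumerative problems.
\newblock {\em Duke Math. J.}, 46:685--724, 1979.

\bibitem[Kle74]{Kleiman}
S.~L. Kleiman.
\newblock The transversality of a general translate.
\newblock {\em Compositio Math.}, 28:287--297, 1974.

\bibitem[KKLV89]{KKLV}
F.~Knop, H.~Kraft, D.~Luna, and T.~Vust.
\newblock Local properties of algebraic group actions.
\newblock In {\em Algebraische Transformationsgruppen und Invariantentheorie}, pages 63--75. Birkh\"auser, Basel, 1989.

\bibitem[KLS14]{KLS}
A.~Knutson, T.~Lam, and D.~E. Speyer.
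\newblock Projections of Richardson varieties.
\newblock {\em J. Reine Angew. Math.}, 687:133--157, 2014.

\bibitem[LS09]{LS}
A.~Leykin and F.~Sottile.
\newblock Galois groups of Schubert problems via homotopy computation.
\newblock {\em Math. Comp.}, 78:1749--1765, 2009.

\bibitem[LR]{LR}
S.~Liao and L.~Rybnikov.
\newblock Maximal transitivity of the cactus group in standard Young tableaux.
\newblock Preprint, 2025.

\bibitem[MSW]{MSW}
A.~Mart\'in del Campo, F.~Sottile, and R.~Williams.
\newblock Classification of Schubert Galois groups in $Gr(4,9)$.
\newblock arXiv:1902.06809.

\bibitem[Rad42]{Rado}
R.~Rado.
\newblock A theorem on independence relations.
\newblock {\em Quart. J. Math. Oxford}, 13:83--89, 1942.

\bibitem[RSSS06]{RSSS}
J.~Ruffo, Y.~Sivan, E.~Soprunova, and F.~Sottile.
\newblock Experimentation and conjectures in the real Schubert calculus for flag manifolds.
\newblock {\em Experiment. Math.}, 15:199--221, 2006.

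\bibitem[SW15]{SW}
F.~Sottile and J.~White.
\newblock Double transitivity of Galois groups in Schubert calculus of Grassmannians.
\newblock {\em Algebr. Geom.}, 2:422--445, 2015.

\bibitem[SY25]{SY}
F.~Sottile and T.~Yahl.
\newblock Galois groups in enumerative geometry and applications.
\newblock {\em Expo. Math.}, 43:125731, 2025.

\bibitem[Vak06]{Vakil}
R.~Vakil.
\newblock Schubert induction.
\newblock {\em Ann. of Math. (2)}, 164:489--512, 2006.

\end{thebibliography}

\end{document}
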